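\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\tH}{\hat{\mathrm{H}}}
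\newcommand{\lw}{{\textstyle\bigwedge}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\uRep}{\underline{Rep}}
\DeclareMathOperator{\uPerm}{\underline{Perm}}

\title{Delannoy-like categories of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harman, Snowden, and Snyder showed that the Delannoy category is semi-simple over every field, that its simple objects have dimension $\pm 1$, and that its Adams operations are trivial. We prove all three statements for every oligomorphic group that preserves a total order and has a regular measure, which answers a question of Snowden and Snyder. We show that such a measure exists exactly when a parity condition holds. We then construct continuum many of these categories, and show that their growth can exceed any prescribed function. Thus, over any field, there is no bound on the growth of a semi-simple pre-Tannakian category; this answers a question of Snowden. We also characterize the discrete semi-simple categories with trivial Adams operations and integer dimensions in characteristic~0.
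\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{s:intro}

A pre-Tannakian category has \emph{moderate growth} if the length of $V^{\otimes n}$ is at most exponential in $n$ for each object $V$. Such categories come from supergroups in characteristic~0 \cite{Del1}, and the semi-simple ones are also understood in positive characteristic \cite{CEO}. Much less is known beyond moderate growth. The first examples were found by interpolation \cite{Del2,Knop}, and Harman and Snowden \cite{HS1} later gave a general construction that starts from an oligomorphic group with a measure.

Applied to $\Aut(\bR,<)$, this construction gives the \emph{Delannoy category}. Harman, Snowden, and Snyder \cite{HSS} worked out its structure, and drew attention to three unusual properties: it is semi-simple in every characteristic, each simple object has dimension $\pm 1$, and the Adams operations on its Grothendieck group are the identity. They deduced the last two from an explicit list of the simple objects. According to Snowden and Snyder \cite[\S 1.1]{SS}, the Delannoy category and its Deligne tensor powers were the only non-trivial semi-simple categories known to have trivial Adams operations.

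In this paper we show that the three properties hold whenever the group preserves a total order, for reasons that do not involve a list of simple objects. We also show that the resulting class of categories is enormous: its members obey no growth bound at all.

\subsection{Ordered groups}

An \emph{ordered group} will mean an oligomorphic permutation group $(G,\Omega)$ together with a $G$-invariant total order on $\Omega$. For such a group, a \emph{$G$-set} is a finite disjoint union of copies of orbits on powers of $\Omega$. A \emph{measure} $\mu$ assigns a ``size'' to each $G$-set and to the fibers of maps between them, and it is \emph{regular} if transitive sets have invertible size. From a measure valued in a field $k$, one builds a $k$-linear tensor category whose objects are the $G$-sets and whose morphisms are invariant matrices. We write $\uRep_k(G;\mu)$ for its Karoubian envelope. Details are in \S\ref{s:oligo}.

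Following Nekrasov and Snowden \cite{NS}, we say that $G$ is \emph{odd} if $Y \times_X Y'$ has an odd number of orbits for all maps $Y \to X \leftarrow Y'$ of transitive $G$-sets. For $\Aut(\bR,<)$, this amounts to the fact that Delannoy numbers are odd.

\subsection{The ultrametric construction}

Our examples come from one operation $\Sigma$ on ordered groups. Given $(H,M)$, consider finite chains $x_1<\cdots<x_n$ in which each gap $(x_i,x_{i+1})$ carries a label $d_i \in M$. When a point is deleted, two gaps merge and the smaller label survives. Up to the action of $H$, these labeled chains are the finite subsets of a new ordered group $(G,\Omega)$. If $M$ is a point then we recover the group of the line.

The operation $\Sigma$ preserves oddness. It also delays information by one step, since $n$ points of $\Omega$ involve only $n-1$ points of $M$. We can therefore apply it infinitely many times, inserting arbitrary finite data at each stage, and still obtain an oligomorphic group.

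\subsection{Main results}

We prove three theorems.

\textit{(a) Ordered groups.} The first extends the three properties to all ordered groups to which they could apply.

\begin{theorem} \label{thm:A}
Let $(G,\Omega)$ be an ordered group and let $k$ be a field. Then $G$ has a regular $k$-valued measure if and only if it is odd. In this case the regular measure $\mu$ is unique, and the following statements hold.
\begin{enumerate}[(a)]
\item $\uRep_k(G;\mu)$ is a semi-simple pre-Tannakian category. Its simple objects are absolutely simple, and its Grothendieck semi-ring does not depend on $k$.
\item Every simple object has dimension $\pm 1$.
\item Every Adams operation on the Grothendieck group is the identity.
\end{enumerate}
\end{theorem}

For $\Aut(\bR,<)$, parts (b) and (c) reprove the assertion on dimensions and Theorem~8.2 of \cite{HSS}. Part (c) gives a positive answer to \cite[Question~1.3]{SS}, and shows that the semi-simplicity assumed there is automatic. In particular, it settles the two test cases proposed there: the wreath product of $\Aut(\bR,<)$ with itself, and Kriz's Delannoy tree category.

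\textit{(b) Growth.} Snowden \cite[Question~1.1]{Sn1} asked how fast tensor powers can grow in a pre-Tannakian category. There is no constraint, even if one insists on all of the properties in Theorem~\ref{thm:A}.

\begin{theorem} \label{thm:B}
Let $\phi \colon \bN \to \bN$ be any function. There is an odd ordered group $(G,\Omega)$ such that, over every field $k$, the category $\uRep_k(G;\mu)$ is generated by a simple object $L$ of dimension $-1$ with
\begin{displaymath}
\len(L^{\otimes n}) \ge \phi(n) \qquad \text{for all $n \ge 2$.}
\end{displaymath}
In fact, there are $2^{\aleph_0}$ such groups whose categories have pairwise non-isomorphic Grothendieck semi-rings.
\end{theorem}

By contrast, a semi-simple category with a generator that is fixed by $\psi^2$ and has simple exterior powers must be the Delannoy category, at least away from small characteristics \cite[Theorem~A]{SS}. Theorem~\ref{thm:B} also rules out a fiber functor theorem for semi-simple categories with a countable list of finitely generated targets (Corollary~\ref{cor:targets}).

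\textit{(c) A converse.} A pre-Tannakian category is \emph{discrete} if every object is a subquotient of an \'etale algebra \cite{HS2}. In this setting we identify the exact source of the three properties.

\begin{theorem} \label{thm:C}
Let $\cT$ be a discrete semi-simple pre-Tannakian category over an algebraically closed field $k$ of characteristic~$0$. The following are equivalent.
\begin{enumerate}[(a)]
\item The Adams operations of $\cT$ are trivial and all dimensions are integers.
\item The Adams operations of $\cT$ are trivial and all simple objects have dimension $\pm 1$.
\item $\cT \cong \uRep_k(G;\mu)$ for a pro-oligomorphic group $G$ and a measure $\mu$ that takes the value $\pm 1$ on every transitive smooth $G$-set.
\end{enumerate}
\end{theorem}

This is only a partial answer to \cite[Question~1.2]{SS}, which asks whether every semi-simple category with trivial Adams operations comes from an oligomorphic group, and whether the group must preserve an order. We have not been able to remove the hypotheses of discreteness and integrality, and we do not know whether the group in (c) always preserves an order.

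\subsection{Connection to other work}

We indicate the closest earlier results, and the ideas that we borrow.
\begin{itemize}
\item The fastest growth previously known to us in a pre-Tannakian category is in \cite{Sn1}, which improved on \cite{Knop}. Kriz \cite{Kr1} obtained arbitrarily high growth for rigid additive categories that are not required to be abelian.
\item Semi-simplicity in Theorem~\ref{thm:A} is proved by the trace argument of \cite[\S 7, Theorem~13.2]{HS1}; see also \cite{CR}. The new step is to work over $\bZ$ and apply Minkowski's theorem. Our use of Tate cohomology is an integral form of the Frobenius functor of \cite{Ost,CEO}, in the spirit of Smith theory \cite{Tre}.
\item For distal classes with odd automorphism groups, Nekrasov and Snowden \cite[Theorem~1.2]{NS} proved that oddness is equivalent to the existence of a regular measure. For ordered groups we remove distality. Our lifting lemma is a hands-on case of the binomiality theorem \cite[Theorem~5.1]{HS1}, and Lemma~\ref{lem:sign} is a version of \cite[Theorem~D]{CHS}.
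\item A single application of $\Sigma$ is classical as a construction of permutation groups: it is a generalized wreath power \cite{Hol}. Similar ordered trees occur in the theory of weakly o-minimal structures, where examples of high arity are also studied \cite{HMMNT}. Tensor categories attached to trees appear in \cite{CR,HNS,Kr2}, and the category for $\Aut(\bR,<) \wr \Aut(\bR,<)$ is due to Snowden \cite{Sn2}. What we add is that $\Sigma$ preserves oddness, and that its infinite iterates give tensor categories.
\end{itemize}

\subsection{Outline}

The paper is organized as follows.
\begin{itemize}
\item In \S\ref{s:oligo}, we recall measures and the associated categories.
\item In \S\ref{s:unimod}, we study measures with values $\pm 1$, and prove Theorem~\ref{thm:C}.
\item In \S\ref{s:ordered}, we find the regular measures on ordered groups, and prove Theorem~\ref{thm:A}.
\item In \S\ref{s:ultra}, we define $\Sigma$ and show that it preserves oddness.
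\item In \S\ref{s:growth}, we iterate $\Sigma$ and prove Theorem~\ref{thm:B}.
\end{itemize}

\subsection{Notation}

The following symbols are used throughout:
\begin{description}[align=right,labelwidth=2.5cm,leftmargin=!]
\item[$k$] a field
\item[{$[n]$}] the set $\{1,\ldots,n\}$
\item[$\bone$] the unit object of a tensor category
\item[$X^{(n)}$] the set of increasing $n$-tuples in a totally ordered set $X$
\item[$\cC(X)$] the object attached to a $G$-set $X$ (see \S\ref{ss:cat})
\item[$\rK$] the Grothendieck group (see \S\ref{ss:adams})
\item[$F(I)$] the set of $I$-types of an age $F$ (see \S\ref{ss:ages})
\item[$\Sigma F$] the ultrametric construction (see \S\ref{ss:sigma})
\end{description}

\section{Generalities on oligomorphic groups} \label{s:oligo}

In this section, we collect the definitions that we need from \cite{HS1}; see also \cite[\S 2]{CHS} and \cite[\S 2]{NS}. Nothing here is new.

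\subsection{Groups and sets}

A permutation group $(G,\Omega)$ is \emph{oligomorphic} if it has finitely many orbits on each $\Omega^n$. The pointwise stabilizers of finite sets then make $G$ a topological group. More generally, a Hausdorff topological group is \emph{pro-oligomorphic} if its open subgroups form a neighborhood basis of the identity and $U \backslash G/V$ is finite for all open subgroups $U$ and $V$. We use the term ``$G$-set'' in one of two senses.
\begin{itemize}
\item In the \emph{absolute setting}, $G$ is pro-oligomorphic, and a $G$-set is a set on which $G$ acts with open stabilizers and finitely many orbits.
\item In the \emph{relative setting}, $(G,\Omega)$ is oligomorphic, and a $G$-set is a finite disjoint union of copies of orbits on the sets $\Omega^n$ for $n \ge 0$.
\end{itemize}
In either setting, $G$-sets are closed under products, disjoint unions, and passage to stable subsets. The automorphism group of a transitive $G$-set $X$ is finite, because the graph of an automorphism is an orbit on $X \times X$. We say that $G$ is \emph{split} if all of these automorphism groups are trivial.

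\subsection{Measures}

Let $R$ be a commutative ring.

\begin{definition} \label{defn:meas}
An $R$-valued \emph{measure} assigns an element $\mu(f) \in R$ to each map $f \colon Y \to X$ of $G$-sets with $X$ transitive, subject to the following axioms.
\begin{enumerate}[(a)]
\item $\mu(f)=1$ if $f$ is an isomorphism.
\item $\mu(f)=\mu(f|_{Y_1})+\mu(f|_{Y_2})$ if $Y=Y_1 \sqcup Y_2$.
\item $\mu(fg)=\mu(f)\mu(g)$ if $f$ and $g$ are composable maps of transitive $G$-sets.
\item $\mu(f)$ is unchanged by base change along a map $X' \to X$ of transitive $G$-sets.
\end{enumerate}
We write $\mu(Y)$ for the measure of the map from $Y$ to a point. The measure is \emph{regular} if $\mu(X)$ is a unit for all transitive $X$.
\end{definition}

By (b), axiom (c) remains true when the source of $g$ is not transitive. Combining this with (d) gives
\begin{equation} \label{eq:prod}
\mu(Y \times_X Z \to X)=\mu(Y \to X) \cdot \mu(Z \to X).
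\end{equation}
If $\mu$ is regular then $\mu(Y \to X)=\mu(Y)/\mu(X)$.

\subsection{Representation categories} \label{ss:cat}

A measure $\mu$ gives an $R$-linear rigid symmetric monoidal category $\uPerm_R(G;\mu)$ \cite[\S 8]{HS1}. It has a self-dual object $\cC(X)$ for each $G$-set $X$. A morphism $\cC(X) \to \cC(Y)$ is a $G$-invariant function $Y \times X \to R$, so the indicator functions $A_O$ of the orbits $O \subset Y \times X$ form a basis of the morphism space. Composition is matrix multiplication, with sums replaced by integrals against $\mu$. We have $\cC(X \sqcup Y)=\cC(X) \oplus \cC(Y)$ and $\cC(X \times Y)=\cC(X) \otimes \cC(Y)$; on morphisms, these are given by block matrices and Kronecker products. The symmetry permutes coordinates. For endomorphisms $f_1,\ldots,f_n$ of $\cC(X)$, the categorical trace is
\begin{equation} \label{eq:trace}
\tr(f_1 \cdots f_n)=\sum_{O} \mu(O) \cdot f_1(x_1,x_2) f_2(x_2,x_3) \cdots f_n(x_n,x_1),
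\end{equation}
where $O$ runs over the orbits on $X^n$, and $x$ is any point of $O$. In particular, $\cC(X)$ has dimension $\mu(X)$. The construction commutes with extension of scalars.

We let $\uRep_R(G;\mu)$ be the Karoubian envelope of $\uPerm_R(G;\mu)$. For $\Aut(\bR,<)$ over a field, this is the category denoted $\uRep^{\mathrm{f}}(G)$ in \cite{HSS}.

\begin{remark} \label{rmk:settings}
Suppose $(G,\Omega)$ is oligomorphic and $\mu$ is a regular measure in the absolute setting. Then $\mu$ restricts to the relative setting, and the two Karoubian envelopes agree. Indeed, any transitive $X$ receives a map $f$ from an orbit $Y$ on some $\Omega^n$. Pull-back followed by push-forward along $f$ is multiplication by the unit $\mu(f)$, so $\cC(X)$ is a summand of $\cC(Y)$. Thus conclusions (a)--(c) of Theorem~\ref{thm:A} also apply to absolute regular measures.
\end{remark}

\subsection{Adams operations} \label{ss:adams}

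Let $\rK$ be the Grothendieck group of a semi-simple pre-Tannakian category. We define $\lw^n V$ to be the image of the operator $a_n=\sum_{\sigma \in \fS_n} \sgn(\sigma) \sigma$ on $V^{\otimes n}$. Put $\lambda_z([V])=\sum_n [\lw^n V] z^n$, and extend this to $\rK$ by $\lambda_z(x+y)=\lambda_z(x)\lambda_z(y)$. The \emph{Adams operations} are the additive maps $\psi^n \colon \rK \to \rK$ defined by
\begin{displaymath}
z \frac{d}{dz} \log \lambda_z(x)=\sum_{n \ge 1} (-1)^{n-1} \psi^n(x) z^n.
\end{displaymath}
In characteristic~0 we have $\psi^{mn}=\psi^m \psi^n$. Moreover, if $M$ is absolutely simple and $c \in \fS_n$ is an $n$-cycle, then the expansion of a power sum in Schur functions gives
\begin{equation} \label{eq:adams}
\text{(coefficient of $[M]$ in $\psi^n[V]$)}=\text{(trace of $c$ on $\Hom(M,V^{\otimes n})$)}.
\end{equation}

\section{Unimodular measures} \label{s:unimod}

In this section, we derive the three Delannoy properties from an arithmetic condition on the measure, and then prove a converse. We work in either of the two settings.

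\subsection{The main theorem}

The condition is the following.

\begin{definition}
A $\bZ$-valued measure $\mu$ is \emph{unimodular} if $G$ is split and $\mu(X)=\pm 1$ for every transitive $G$-set $X$.
\end{definition}

In the absolute setting, the second condition implies the first: if $X$ is transitive with automorphism group $\Gamma$, then $X \to X/\Gamma$ has measure $\#\Gamma$, as one sees by base changing this map along itself.

\begin{theorem} \label{thm:unimod}
Let $\mu$ be a unimodular measure and let $k$ be a field.
\begin{enumerate}[(a)]
\item $\uRep_k(G;\mu)$ is a semi-simple pre-Tannakian category with absolutely simple simples. The ring $\rK$, its basis of simple classes, and the map $\lambda_z$ do not depend on $k$.
\item Every simple object has dimension $\pm 1$.
\item We have $\psi^n=\mathrm{id}$ for all $n \ge 1$.
\end{enumerate}
\end{theorem}

We fix a unimodular measure $\mu$ until the end of \S\ref{ss:tate}. We first describe the category over $\bZ$, which gives (a) and (b). We then obtain (c) from Tate cohomology.

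\subsection{The category over the integers}

For a prime $p$, let $c$ be the cyclic shift on $X^p$, and let $\Delta \subset X^p$ be the diagonal.

\begin{lemma} \label{lem:free}
If $G$ is split then $\langle c \rangle$ acts freely on the set of $G$-orbits on $X^p \setminus \Delta$.
\end{lemma}

\begin{proof}
If $c$ preserves an orbit $O$, then it is an automorphism of $O$, and is therefore the identity on $O$. This means that $O \subset \Delta$.
\end{proof}

Let $E_X$ be the endomorphism ring of $\cC(X)$ over $\bZ$. By \eqref{eq:trace}, the trace of $A_O A_{O'}$ is $\mu(O)=\pm 1$ if $O'$ is the transpose of $O$, and is $0$ otherwise. Hence the form $\tr(fg)$ is non-degenerate on $E_X \otimes k$ for every field $k$.

\begin{lemma} \label{lem:modp}
If $k$ has characteristic $p>0$ then $E_X \otimes k$ is semi-simple.
\end{lemma}

\begin{proof}
Let $f \in E_X \otimes k$, and compute $\tr(f^p)$ by \eqref{eq:trace}. The orbits $O$ and $cO$ make the same contribution, so by Lemma~\ref{lem:free} only the orbits in $\Delta$ matter. Since $\mu$ takes values in the prime field, we obtain $\tr(f^p)=\tr(f)^p$. It follows that nilpotent elements have trace~0. If $f$ is in the Jacobson radical then $fg$ is nilpotent for all $g$, and so $f=0$ by non-degeneracy.
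\end{proof}

\begin{lemma} \label{lem:minkowski}
The ring $E_X$ is a finite product of matrix rings $\rM_m(\bZ)$.
\end{lemma}

\begin{proof}
The ring $E_X$ is a free $\bZ$-module of finite rank, and $E_X \otimes \overline{\bF}_p$ is semi-simple for every $p$. We use two standard facts \cite[Ch.~II]{DI}. An algebra that is finitely generated as a module is separable if it is so modulo every maximal ideal of the base. A separable algebra is Azumaya over its center, and its center is separable.

Thus the center of $E_X$ is finite \'etale over $\bZ$. It is a product of rings of integers of number fields with discriminant $\pm 1$, so it is $\bZ^r$ by Minkowski's theorem. Therefore $E_X$ is a product of Azumaya algebras over $\bZ$. The Brauer group of $\bZ$ vanishes, by the Albert--Brauer--Hasse--Noether theorem. Each factor is thus the endomorphism ring of a finitely generated projective $\bZ$-module, and so it is a matrix ring.
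\end{proof}

Call an object $L$ of $\uRep_{\bZ}(G;\mu)$ \emph{elementary} if $\End(L)=\bZ$.

\begin{lemma} \label{lem:elem}
Every object of $\uRep_{\bZ}(G;\mu)$ is a finite direct sum of elementary objects. There are no non-zero maps between non-isomorphic elementary objects. Every elementary object has dimension $\pm 1$.
\end{lemma}

\begin{proof}
An object $V$ is the image of an idempotent $e$ in some $E_X$. By Lemma~\ref{lem:minkowski}, $\End(V)=eE_Xe$ is again a product of matrix rings over $\bZ$. The diagonal matrix units decompose $V$ into elementary objects. If $L$ and $L'$ are elementary, then $\End(L \oplus L')$ is such a product in which $1$ is a sum of two idempotents of rank one. It is therefore $\bZ \times \bZ$ or $\rM_2(\bZ)$. In the first case there are no non-zero maps between $L$ and $L'$, and in the second case they are isomorphic.

Finally, write $\cC(X)=\bigoplus L_i^{\oplus m_i}$ with the $L_i$ elementary and pairwise non-isomorphic. On the factor $\rM_{m_i}(\bZ)$ of $E_X$, the categorical trace is $\dim(L_i)$ times the usual trace. Since the trace form is non-degenerate modulo every prime, $\dim(L_i)=\pm 1$.
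\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unimod}(a,b)]
Morphism spaces commute with extension of scalars. By Lemma~\ref{lem:elem}, the finite direct sums of the objects $L \otimes k$, with $L$ elementary, form a semi-simple abelian category in which each simple has endomorphism ring $k$. This category contains every $\cC(X)$, so it is all of $\uRep_k(G;\mu)$. Tensor products can be decomposed over $\bZ$. This proves everything except the assertion about $\lambda_z$.

For that, it suffices to show that $a_n$ has torsion-free cokernel on $\Hom(M,V^{\otimes n})$ for all objects $M$ and $V$ over $\bZ$, since its rank is then the same over every field. The property passes to summands, so we may take $M=\cC(Y)$ and $V=\cC(X)$. The lattice in question is then the permutation module of $\fS_n$ on the set of $G$-orbits on $X^n \times Y$. An orbit on which two of the $X$-coordinates agree is fixed by a transposition, so it is killed by $a_n$. The group $\fS_n$ permutes the remaining orbits freely, because $G$ is split. As $a_n$ has torsion-free cokernel on $\bZ[\fS_n]$, the result follows.
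\end{proof}

\subsection{Tate cohomology} \label{ss:tate}

Fix a prime $p$. For a lattice $N$ with an action of the cyclic group $\langle c \rangle$ of order $p$, put $s=1+c+\cdots+c^{p-1}$ and
\begin{displaymath}
\tH^0(N)=\ker(c-1)/sN, \qquad \tH^{-1}(N)=\ker(s)/(c-1)N.
\end{displaymath}
These are finite dimensional $\bF_p$-vector spaces.

\begin{lemma} \label{lem:herbrand}
The trace of $c$ on $N$ is $\dim \tH^0(N)-\dim \tH^{-1}(N)$.
\end{lemma}

\begin{proof}
Both sides are additive and depend only on $N \otimes \bQ$; for the right side, this is the basic property of the Herbrand quotient \cite[Ch.~VIII, \S 4]{Ser}. The rational representation group of $\langle c \rangle$ is spanned by the trivial and regular representations. For the corresponding lattices, both sides are $1$ and $0$ respectively.
\end{proof}

\begin{lemma} \label{lem:tate}
Let $M$ and $V$ be objects of $\uRep_{\bZ}(G;\mu)$ and put $N=\Hom(M,V^{\otimes p})$. Then $\tH^{-1}(N)=0$ and $\tH^0(N) \cong \Hom(M,V) \otimes \bF_p$.
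\end{lemma}

\begin{proof}
First suppose that $V=\cC(X)$. By Lemma~\ref{lem:free}, there is a $G$-stable subset $D$ with
\begin{displaymath}
X^p=\Delta \sqcup D \sqcup cD \sqcup \cdots \sqcup c^{p-1}D.
\end{displaymath}
Thus $N$ is the direct sum of $\Hom(M,\cC(X))$, on which $c$ acts trivially, and a free $\bZ[\langle c \rangle]$-module. This proves the lemma for $\cC(X)$. It also shows that the inclusion $i \colon \cC(\Delta) \to \cC(X^p)$ and the projection $\pi \colon \cC(X^p) \to \cC(\Delta)$ induce inverse isomorphisms on Tate cohomology.

Now let $V$ be the image of an idempotent $e \in E_X$. The Tate cohomology for $V$ is the image of the idempotent that $e^{\otimes p}$ induces on the Tate cohomology for $\cC(X)$. In particular, $\tH^{-1}$ vanishes. On $\tH^0=\Hom(M,\cC(X)) \otimes \bF_p$, this idempotent is composition with $\pi e^{\otimes p} i$, which is the matrix $(x,y) \mapsto e(x,y)^p$. Since $e$ has integer entries, this matrix is congruent to $e$ modulo $p$. The image is therefore $\Hom(M,V) \otimes \bF_p$.
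\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unimod}(c)]
By (a) we may assume $k=\bQ$, and it is then enough to treat $\psi^p$ for $p$ prime. Let $M$ and $V$ be elementary. By \eqref{eq:adams} and Lemmas~\ref{lem:herbrand} and~\ref{lem:tate}, the coefficient of $[M]$ in $\psi^p[V]$ is the rank of $\Hom(M,V)$. Hence $\psi^p[V]=[V]$.
\end{proof}

\begin{corollary} \label{cor:binom}
For every object $V$ of $\uRep_k(G;\mu)$ we have $[\lw^n V]=\binom{[V]}{n}$ in $\rK \otimes \bQ$. The only self-dual simple object is $\bone$.
\end{corollary}

\begin{proof}
The definition of $\psi^n$ now gives $\lambda_z(x)=(1+z)^x$. In particular, $[L]^2=2[\lw^2 L]+[L]$. If $L \ne \bone$ is simple, it follows that $\bone$ has even multiplicity in $L \otimes L$. This multiplicity would be $1$ if $L$ were self-dual.
\end{proof}

\subsection{The converse}

We now work in the absolute setting.

\begin{proposition} \label{prop:converse}
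Let $\mu$ be a regular measure valued in a field $k$ of characteristic~$0$. Suppose that $\uRep_k(G;\mu)$ is semi-simple with trivial Adams operations. Then $G$ is split. If moreover $\mu(X) \in \bZ$ for all $G$-sets $X$, then $\mu$ is unimodular.
\end{proposition}

\begin{proof}
Let $X$ be transitive and let $p$ be a prime. Apply \eqref{eq:adams} with $M=\bone$ and $V=\cC(X)$. The space $\Hom(\bone,\cC(X^p))$ is the permutation representation on the orbits on $X^p$, so we find that $c$ preserves exactly one orbit, namely $\Delta$. If $X$ had an automorphism $\sigma$ of order $p$, then the points $(x,\sigma x,\ldots,\sigma^{p-1}x)$ would form a second such orbit. Since $\Aut(X)$ is finite, it is trivial. Thus $G$ is split.

Now suppose that all $G$-sets have integer measure. For a map $f \colon Y \to X$ with $X$ transitive, $\mu(f)=\mu(Y)/\mu(X)$ is rational. By \eqref{eq:prod}, the $n$-fold fiber power of $Y$ over $X$ has measure $\mu(X)\mu(f)^n$. This is an integer for every $n$, and so $\mu(f) \in \bZ$.

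Put $t=\mu(X) \ne 0$. Let $O_1,\ldots,O_r$ represent the $\langle c \rangle$-orbits on the set of $G$-orbits on $X^p \setminus \Delta$. Mapping each $O_j$ to $X$ by the first coordinate, we obtain from Lemma~\ref{lem:free} that
\begin{displaymath}
t^p-t=p \sum_j \mu(O_j)=pt \sum_j \mu(O_j \to X).
\end{displaymath}
Hence $t^{p-1} \equiv 1 \pmod{p}$. No prime divides $t$, and so $t=\pm 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Theorem~\ref{thm:unimod} shows that (c) implies (b), and clearly (b) implies (a). By \cite[Corollary~1.4]{HS2}, a discrete semi-simple pre-Tannakian category over an algebraically closed field is equivalent to $\uRep_k(G;\mu)$ for some pro-oligomorphic group $G$ and regular measure $\mu$. Since $\mu(X)$ is the dimension of $\cC(X)$, Proposition~\ref{prop:converse} shows that (a) implies (c).
\end{proof}

\section{Ordered groups} \label{s:ordered}

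In this section, we determine the regular measures on an ordered group $(G,\Omega)$. We work in the relative setting.

\subsection{The main theorem}

Every $G$-set carries an invariant total order: order each orbit lexicographically, and put the orbits one after another. We fix such orders. If $\sigma$ is a non-trivial automorphism of a transitive $G$-set, then either $\sigma x>x$ for all $x$ or $\sigma x<x$ for all $x$. This is impossible, since $\sigma$ has finite order. Thus $G$ is split.

\begin{theorem} \label{thm:ordered}
The following conditions are equivalent.
\begin{enumerate}[(a)]
\item $G$ has a regular measure valued in some field.
\item $G$ is odd.
\item $G$ has a unimodular measure $\mu$.
\end{enumerate}
When they hold, every regular measure valued in a field is obtained from $\mu$ by extension of scalars. Moreover, $\mu(X)=(-1)^{m}$ for transitive $X$, where $m$ is the number of orbits on $X^{(2)}$.
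\end{theorem}

Theorem~\ref{thm:A} follows at once from Theorems~\ref{thm:ordered} and~\ref{thm:unimod}. The proof of Theorem~\ref{thm:ordered} needs three lemmas.

\subsection{Binomial coefficients}

Let $f \colon Y \to X$ be a map with $X$ transitive. Write $Y^{(n)}_{/X}$ for the $G$-set of increasing $n$-tuples that lie in one fiber of $f$, and $f^{(n)}$ for its map to $X$. By convention, $f^{(0)}$ is the identity. These are just the $n$-element subsets of the fibers, so $f^{(n)}$ does not depend on the order up to isomorphism. Let $\bZ\langle t \rangle$ be the ring of integer-valued polynomials, which has basis $\binom{t}{n}$ for $n \ge 0$.

\begin{lemma} \label{lem:binom}
Let $\nu$ be an $R$-valued measure. The additive map $\bZ\langle t \rangle \to R$ given by $\binom{t}{n} \mapsto \nu(f^{(n)})$ is a ring homomorphism.
\end{lemma}

\begin{proof}
Let $c_{ab}^n$ be the number of pairs of subsets of $[n]$, of sizes $a$ and $b$, with union $[n]$. Then $\binom{t}{a}\binom{t}{b}=\sum_n c^n_{ab} \binom{t}{n}$. Because $Y$ is ordered, $Y^{(a)}_{/X} \times_X Y^{(b)}_{/X}$ is the disjoint union over $n$ of $c^n_{ab}$ copies of $Y^{(n)}_{/X}$. Now apply \eqref{eq:prod}.
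\end{proof}

In particular, $\nu(f^{(n)})=\binom{\nu(f)}{n}$ if $R$ is a domain of characteristic~0.

\begin{lemma} \label{lem:sign}
A regular measure $\nu$ valued in a domain of characteristic~$0$ is unimodular.
\end{lemma}

\begin{proof}
Let $X$ be transitive, and let $g \colon X^{(2)} \to X$ be the first projection. Put $t=\nu(X)$ and $u=\nu(g)$. The source of $g^{(j)}$ is $X^{(j+1)}$, and so $\binom{t}{j+1}=t\binom{u}{j}$. Since $t \ne 0$, the case $j=1$ gives $u=(t-1)/2$. The case $j=2$ then becomes
\begin{displaymath}
\frac{(t-1)(t-2)}{6}=\frac{(t-1)(t-3)}{8},
\end{displaymath}
that is, $t^2=1$. All values of $\nu$ are therefore integers, and we have seen that $G$ is split.
\end{proof}

\begin{lemma} \label{lem:lift}
A measure $\nu$ valued in a field $k$ of characteristic $p>0$ is the reduction of a $\bZ_p$-valued measure.
\end{lemma}

\begin{proof}
By Mahler's theorem, $\bZ\langle t \rangle/p$ is the ring of locally constant functions $\bZ_p \to \bF_p$. Every homomorphism from this ring to a field is evaluation at a unique point of $\bZ_p$. By Lemma~\ref{lem:binom}, there is thus a unique $\mu(f) \in \bZ_p$ such that
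\begin{displaymath}
P_f(z):=\sum_{n \ge 0} \nu(f^{(n)}) z^n=(1+z)^{\mu(f)} \qquad \text{in $\bF_p[[z]]$.}
\end{displaymath}
The coefficient of $z$ shows that $\mu(f)$ reduces to $\nu(f)$. We check that $\mu$ is a measure.

If $f$ is an isomorphism then $P_f=1+z$. The formation of $f^{(n)}$ commutes with base change, which gives axiom (d). If $Y=Y_1 \sqcup Y_2$, then a finite subset of a fiber is a pair of finite subsets of the two pieces, so $P_f=P_{f|Y_1} P_{f|Y_2}$ by \eqref{eq:prod}. This gives axiom (b).

Finally, let $g \colon Z \to Y$ and $f \colon Y \to X$ be maps of transitive sets. An $n$-element subset of a fiber of $fg$ consists of a point $(y_1<\cdots<y_r)$ of $Y^{(r)}_{/X}$ together with a subset of each $g^{-1}(y_i)$, of some size $n_i \ge 1$, where $\sum n_i=n$. For fixed $n_1,\ldots,n_r$, the set of such data has measure $\prod_i \nu(g^{(n_i)})$ over each orbit on $Y^{(r)}_{/X}$, by base change and \eqref{eq:prod}. Summing, we obtain
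\begin{displaymath}
P_{fg}(z)=\sum_{r \ge 0} \nu(f^{(r)}) (P_g(z)-1)^r=P_g(z)^{\mu(f)}=(1+z)^{\mu(f)\mu(g)}.
\end{displaymath}
This gives axiom (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordered}]
Suppose (c) holds, and let $Y \to X \leftarrow Y'$ be maps of transitive sets. Then $\mu(Y \to X)$ is the sum of $\mu(O \to Y')$ over the orbits $O$ on $Y \times_X Y'$. All of these numbers are $\pm 1$, so the number of orbits is odd. Thus (b) holds.

Suppose (b) holds. Define $\nu(Y \to X) \in \bF_2$ to be the number of orbits on $Y$. Axioms (a)--(c) of Definition~\ref{defn:meas} are clear, and (d) is exactly oddness. This measure is regular, so (a) holds.

Now let $\nu$ be a regular measure valued in a field. In characteristic~0, it is unimodular by Lemma~\ref{lem:sign}. In characteristic $p$, it lifts to $\bZ_p$ by Lemma~\ref{lem:lift}; the lift is regular, and so Lemma~\ref{lem:sign} applies to it. In both cases, $\nu$ comes from a unimodular measure, and so (a) implies (c).

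It remains to prove the formula, which also gives uniqueness. If $\mu$ is unimodular and $X$ is transitive, then $m \equiv \mu(X^{(2)})=\binom{\mu(X)}{2} \pmod{2}$. This binomial coefficient is $0$ if $\mu(X)=1$, and is $1$ if $\mu(X)=-1$.
\end{proof}

\section{The ultrametric construction} \label{s:ultra}

In this section, we define the operation $\Sigma$ and prove that it preserves oddness. Since we will later pass to a limit, we first encode ordered groups by finite data.

\subsection{Ages} \label{ss:ages}

An \emph{age} $F$ consists of finite sets $F_n$ for $n \ge 0$, with $F_0=\{\ast\}$, and a restriction map $\iota^* \colon F_n \to F_m$ for each increasing injection $\iota \colon [m] \to [n]$, compatible with identities and composition. The age of an ordered group is given by $F_n=G \backslash \Omega^{(n)}$.

For a finite set $I$, an \emph{$I$-type} of $F$ is a pair $(\pi,t)$, where $\pi \colon I \to [n]$ is a surjection and $t \in F_n$. Let $F(I)$ be the set of $I$-types. A map $u \colon J \to I$ induces a restriction map $u^* \colon F(I) \to F(J)$: factor $\pi u$ as a surjection $\pi'$ followed by an increasing injection $\iota$, and put $u^*(\pi,t)=(\pi',\iota^* t)$. For the age of an ordered group we have $F(I)=G \backslash \Omega^I$.

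An \emph{amalgamation problem} consists of finite sets $J$ and $K$, and types $\beta \in F(J)$ and $\gamma \in F(K)$ with the same restriction $\alpha$ to $I=J \cap K$. A \emph{solution} is an element of $F(J \cup K)$ that restricts to both $\beta$ and $\gamma$. We say that $F$ is \emph{odd} if every problem has an odd number of solutions.

\begin{proposition} \label{prop:ages}
We have the following:
\begin{enumerate}[(a)]
\item An ordered group is odd if and only if its age is odd.
\item Every odd age is isomorphic to the age of an ordered group.
\item An age is odd provided that every problem with $\#(J \setminus I)=\#(K \setminus I)=1$ has an odd number of solutions.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The types $\alpha,\beta,\gamma$ are orbits $O_\alpha,O_\beta,O_\gamma$, and the solutions are the orbits on $O_\beta \times_{O_\alpha} O_\gamma$. Every diagram $Y \to X \leftarrow Y'$ of transitive $G$-sets has this form. Indeed, choose $a \in X$ and points $b \in Y$ and $b' \in Y'$ above it, all regarded as tuples in $\Omega$. Then $Y$ and $Y'$ are isomorphic over $X$ to the orbits of $(a,b)$ and $(a,b')$.

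(b) Regard $t \in F_n$ as a relational structure on the ordered set $[n]$: for $m \ge 1$ and $s \in F_m$, the relation $R_s$ holds on an increasing $m$-tuple $\iota$ when $\iota^*t=s$. The structures isomorphic to these form a hereditary class with finitely many members of each size, up to isomorphism. The class has the amalgamation property, also over the empty structure, because an odd number is not zero. By Fra\"iss\'e's theorem \cite[\S 2.6]{Cam}, it is the class of finite substructures of a homogeneous structure $\Omega$. The group $\Aut(\Omega)$ preserves the order and has age $F$.

(c) We use induction on $\#(J \setminus I)+\#(K \setminus I)$. If $J=I$ or $K=I$, there is a unique solution. By symmetry and the hypothesis, we may otherwise assume that there is a set $J'$ with $I \subsetneq J' \subsetneq J$. To solve $(\beta,\gamma)$ is to choose a solution $\delta$ of $(\beta|_{J'},\gamma)$, and then a solution of $(\beta,\delta)$. Both of these problems are smaller. The number of solutions is thus a sum of an odd number of odd numbers.
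\end{proof}

\subsection{The construction} \label{ss:sigma}

Let $F$ be an age. Put $(\Sigma F)_0=\{\ast\}$ and
\begin{displaymath}
(\Sigma F)_n=F([n-1]) \qquad \text{for $n \ge 1$.}
\end{displaymath}
Let $\iota \colon [m] \to [n]$ be an increasing injection with $m \ge 1$, and let $(\pi,t) \in F([n-1])$. For $j \in [m-1]$, choose $u(j)$ in the range $\iota(j) \le u(j)<\iota(j+1)$ so that $\pi(u(j))$ is minimal. We define $\iota^*(\pi,t)=u^*(\pi,t)$. This depends only on $\pi u$, and not on the choice of $u$. It is compatible with composition because taking minima is associative. Thus $\Sigma F$ is an age.

If $F$ is the age of $(H,M)$, then $(\Sigma F)_n$ is the set of $H$-orbits of label vectors $(d_1,\ldots,d_{n-1})$ in $M^{n-1}$, as in the introduction. We think of $d_i$ as a label $d(z_i,z_{i+1})$ on a chain $z_1<\cdots<z_n$, and we put
\begin{displaymath}
d(z_i,z_j)=\min(d_i,\ldots,d_{j-1}) \qquad \text{for $i<j$.}
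\end{displaymath}
Restriction to a subchain is then restriction of the function $d$.

\begin{example}
If $M$ is a point then $\Sigma F$ is the age of $\Aut(\bR,<)$. If $M=[r]$, with $H$ trivial, then $\Sigma F$ is the age of the $r$-fold wreath power of $\Aut(\bR,<)$ acting on the lexicographically ordered set $\bR^r$. Here $d(x,y)$ is the first coordinate in which $x$ and $y$ differ. If $(H,M)=(\Aut(\bR,<),\bR)$, then $\Sigma F$ describes planar rooted trees whose nodes are arranged in levels, and $\#(\Sigma F)_n=1,1,3,13,75$ for $n=1,\ldots,5$.
\end{example}

\begin{theorem} \label{thm:sigma}
If $F$ is odd then so is $\Sigma F$.
\end{theorem}

By Proposition~\ref{prop:ages}, we may assume that $F$ is the age of an odd ordered group $(H,M)$. For a finite non-empty set $I$, let $T(I)$ be the $H$-set of pairs $(\pi,d)$, where $\pi \colon I \to [n]$ is a surjection and $d \in M^{n-1}$. Let $T(\varnothing)$ be a point. Restriction of chains gives $H$-maps $T(I) \to T(J)$ for $J \subset I$, and $(\Sigma F)(I)=H \backslash T(I)$. Let $x$ and $y$ be distinct elements not in $I$, and consider the restriction map
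\begin{displaymath}
\rho \colon T(I \cup \{x,y\}) \to T(I \cup \{x\}) \times_{T(I)} T(I \cup \{y\}).
\end{displaymath}
The theorem rests on the following lemma.

\begin{lemma} \label{lem:fiber}
Let $w$ be a point of the target of $\rho$, with stabilizer $U \subset H$. Then $U$ has an odd number of orbits on $\rho^{-1}(w)$.
\end{lemma}

\begin{proof}
The point $w$ consists of a labeled chain $z_1<\cdots<z_n$, given by its image in $T(I)$, together with a way of adding $x$ and a way of adding $y$. If $x$ or $y$ is placed at one of the $z_i$, then $\rho^{-1}(w)$ is a single point. Assume that this is not the case.

To treat the ends of the chain uniformly, add formal points $z_0$ and $z_{n+1}$, and give every gap adjacent to one of them the label $-\infty$, which is smaller than all of $M$. If $x$ and $y$ lie in different gaps, then $\rho^{-1}(w)$ is again a single point. So suppose that both lie in the gap $(z_i,z_{i+1})$, which has label $e$. Put
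\begin{displaymath}
(a,b)=(d(z_i,x),d(x,z_{i+1})), \qquad (a',b')=(d(z_i,y),d(y,z_{i+1})).
\end{displaymath}
Then $\min(a,b)=\min(a',b')=e$. Note that $a$ and $a'$ are both $-\infty$ if $i=0$, and both lie in $M$ otherwise. The same holds for $b$ and $b'$, with $i=n$ in place of $i=0$.

The fiber contains a point with $x=y$ if and only if $(a,b)=(a',b')$, and this point is then unique. The points of the fiber with $x<y$ correspond to the elements $v=d(x,y)$ of $M$ satisfying
\begin{equation} \label{eq:v}
\min(a,v)=a', \qquad \min(v,b')=b.
\end{equation}
The points with $y<x$ are described by the same equations with $(a,b)$ and $(a',b')$ exchanged.

Suppose that $(a,b)=(a',b')$. Then both systems of equations say that $v \ge \max(a,b)$. The fiber is the union of a fixed point and two copies of the $U$-set $\{v \in M \mid v \ge \max(a,b)\}$. It therefore has an odd number of orbits.

Suppose that $(a,b) \ne (a',b')$. Since both pairs have minimum $e$, after exchanging $x$ and $y$ if necessary we have $a \ge a'$ and $b \le b'$. A point with $y<x$ would require $a' \ge a$ and $b' \le b$, so there is none. We claim that \eqref{eq:v} has exactly one solution.
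\begin{itemize}
\item If $a>a'$, the first equation forces $v=a'$, which lies in $M$. Since $a>e$, we have $b=e=\min(a',b')$, so the second equation holds.
\item If $b<b'$, the second equation forces $v=b$, which lies in $M$. Since $b'>e$, we have $a'=e=\min(a,b)$, so the first equation holds.
\end{itemize}
Thus the fiber is a single point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sigma}]
By Proposition~\ref{prop:ages}(c), it is enough to consider a problem $(\beta,\gamma)$ for $\Sigma F$ with $J=I \cup \{x\}$ and $K=I \cup \{y\}$. The types $\alpha,\beta,\gamma$ are $H$-orbits $O_\alpha \subset T(I)$, $O_\beta \subset T(J)$, and $O_\gamma \subset T(K)$. The solutions are the $H$-orbits on $\rho^{-1}(O_\beta \times_{O_\alpha} O_\gamma)$. The fiber product has an odd number of orbits, because $H$ is odd. Above each of them lie an odd number of orbits, by Lemma~\ref{lem:fiber}.
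\end{proof}

\section{Arbitrary growth} \label{s:growth}

In this section, we apply $\Sigma$ infinitely many times and estimate the growth of the resulting categories.

\subsection{Infinite iteration}

For an age $F$ and $r \in \bN$, let $r+F$ be the age obtained by adjoining $r$ distinguished points below all the others. Thus $(r+F)_n$ is the set of pairs $(S,t)$ with $S \subset [r]$ and $t \in F_{n-\#S}$, with the evident restriction maps. We identify $(r+F)_0$ with $\{\ast\}$. If $F$ is the age of $(H,M)$, then $r+F$ is the age of $(H,[r] \sqcup M)$, where $H$ fixes $[r]$. These two ordered groups have the same $H$-sets up to isomorphism. Hence $r+F$ is odd whenever $F$ is.

Say that two ages \emph{agree to level $n$} if their sets and restriction maps coincide in degrees at most $n$. Any two ages agree to level~0. If $F$ and $F'$ agree to level $n$, then by inspection of the definitions $r+F$ and $r+F'$ agree to level $n$, while $\Sigma F$ and $\Sigma F'$ agree to level $n+1$.

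\begin{proposition} \label{prop:limit}
To each sequence $r_1,r_2,\ldots$ in $\bN$ one can attach an odd age $E$ with the following properties.
\begin{enumerate}[(a)]
\item $\#E_1=\#E_2=1$.
\item For $j \ge 1$, the number $\#E_{j+2}$ depends only on $r_1,\ldots,r_j$, and is at least $r_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Phi_j(F)=r_j+\Sigma F$, and let $P$ be the age of a one-point set, which is odd. For $i \le j$, the age
\begin{displaymath}
F^{i,j}=\Phi_i \Phi_{i+1} \cdots \Phi_j(P)
\end{displaymath}
is odd by Theorem~\ref{thm:sigma}. Each $\Phi$ raises the level of agreement by one, so $F^{i,j'}$ agrees with $F^{i,j}$ to level $j-i+1$ for all $j' \ge j$. There is therefore a unique age $F^i$ that agrees with $F^{i,j}$ to level $j-i+1$ for every $j \ge i$. It satisfies
\begin{displaymath}
F^i=r_i+\Sigma F^{i+1}.
\end{displaymath}
It is odd, because a given amalgamation problem involves only degrees at most $\#(J \cup K)$.

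Let $E=\Sigma\Sigma F^1$, which is odd. For every age $F$, the set $(\Sigma F)_1$ is a point and $(\Sigma F)_2 \cong F_1$. This gives (a). The age $E$ agrees with $\Sigma\Sigma F^{1,j}$ to level $j+2$, which gives the first part of (b). Finally, for every age $F$ we have $\#(\Sigma F)_{n+1} \ge \#F_n$ and $\#(r+F)_n \ge \#F_n$, and also $\#(r+F)_1 \ge r$. Hence
\begin{displaymath}
\#E_{j+2} \ge \#F^1_j \ge \#F^2_{j-1} \ge \cdots \ge \#F^j_1 \ge r_j. \qedhere
\end{displaymath}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Fix a sequence $(r_j)$, and let $(G,\Omega)$ be an ordered group with the age $E$ of Proposition~\ref{prop:limit}. It is odd, so it has a unimodular measure $\mu$, and Theorem~\ref{thm:unimod} applies. The assertions to be proved do not depend on the field, so we take $k=\bQ$. Put $V=\cC(\Omega)$.

\begin{lemma} \label{lem:gen}
We have $V=\bone \oplus L \oplus L^{\vee}$, where $L$ is simple of dimension $-1$ and generates the category.
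\end{lemma}

\begin{proof}
By Proposition~\ref{prop:limit}(a), $G$ has one orbit on $\Omega$ and three on $\Omega^2$. Thus $\bone$ occurs once in $V$, and $\End(V)$ has dimension three. It follows that $V=\bone \oplus L \oplus L'$ for distinct non-trivial simples $L$ and $L'$. The object $V$ is self-dual and $L$ is not (Corollary~\ref{cor:binom}), so $L'=L^{\vee}$. There is one orbit on $\Omega^{(2)}$, so $\mu(\Omega)=-1$ by Theorem~\ref{thm:ordered}. Hence $\dim(L)=-1$. Every object is a summand of a sum of tensor powers of $V$, and so $L$ generates.
\end{proof}

\begin{lemma} \label{lem:length}
For $n \ge 2$ we have $\len(L^{\otimes n}) \ge 3^{-n} \sqrt{r_{2n-2}}$.
\end{lemma}

\begin{proof}
Give $\rK \otimes \bR$ the Euclidean norm for which the simple classes are orthonormal, and write $\|W\|$ for the norm of $[W]$. Then $\|W\|^2=\dim \End(W)$ and $\|W\| \le \len(W)$. By adjunction, $L^{\otimes a} \otimes (L^{\vee})^{\otimes b}$ has the same norm as $L^{\otimes(a+b)}$. The norm of $L^{\otimes m}$ is non-decreasing in $m$, because $f \mapsto f \otimes \mathrm{id}_L$ is injective. Now $V^{\otimes n}$ is a direct sum of $3^n$ objects of the form $L^{\otimes a} \otimes (L^{\vee})^{\otimes b}$ with $a+b \le n$. The triangle inequality gives
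\begin{displaymath}
\|V^{\otimes n}\| \le 3^n \|L^{\otimes n}\| \le 3^n \len(L^{\otimes n}).
\end{displaymath}
On the other hand, $\|V^{\otimes n}\|^2$ is the number of orbits on $\Omega^{2n}$. This is at least $\#E_{2n}$, which is at least $r_{2n-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The first statement follows from Lemmas~\ref{lem:gen} and~\ref{lem:length}, for any sequence such that $r_{2n-2} \ge 9^n \phi(n)^2$ for all $n \ge 2$.

For the second statement, choose such a sequence one term at a time. Given $r_1,\ldots,r_{j-1}$, Proposition~\ref{prop:limit}(b) shows that there are two permissible values of $r_j$ for which the numbers $\#E_{j+2}$ differ, and that later choices do not change these numbers. We thus obtain $2^{\aleph_0}$ different sequences $(\#E_n)_n$.

The multiplicity of $\bone$ in $V^{\otimes n}$ is $\sum_{m \le n} s(n,m) \cdot \#E_m$, where $s(n,m)$ is the number of surjections $[n] \to [m]$. Hence the sequence $(\#E_n)_n$ is determined by the Grothendieck semi-ring together with its element $[V]$. Each of these semi-rings is countable, so it accounts for at most countably many of the sequences. There are therefore $2^{\aleph_0}$ isomorphism classes of semi-rings.
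\end{proof}

\begin{corollary} \label{cor:targets}
Let $\cT_1,\cT_2,\ldots$ be finitely generated pre-Tannakian categories over $k$. There is a finitely generated semi-simple pre-Tannakian category over $k$, with trivial Adams operations, that admits no tensor functor to any $\cT_i$.
\end{corollary}

\begin{proof}
There is a countable list of objects $W_1,W_2,\ldots$ of these categories such that every object of every $\cT_i$ is a subquotient of some $W_j$. Apply Theorem~\ref{thm:B} with $\phi(n)=1+\max_{j \le n} \len(W_j^{\otimes n})$. A tensor functor sends each simple object to a non-zero object, since dimensions are preserved. As the source is semi-simple, the functor does not decrease lengths. If it sent $L$ to a subquotient of $W_j$, we would have $\phi(n) \le \len(W_j^{\otimes n})$ for all $n \ge 2$. This is false for $n \ge j$.
\end{proof}

\end{document}
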